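# The Komlós–Major–Tusnády theorem under geometric dependence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a stationary $\mathbb R^d$-valued function of an i.i.d. sequence whose dependence on distant coordinates decays exponentially in $L^1$. We prove that its partial sums $S_n$ can be coupled with a Brownian motion with error $O(\log n)$ if and only if $\mathbb Ee^{a|S_m|}$ grows at most exponentially in $m$ for some $a>0$. No smoothness, regeneration or nondegeneracy is assumed. It follows that $\log T/\sqrt T$ is the exact order of the Wasserstein distance in the functional central limit theorem for nonlinear multivariate Hawkes processes with exponentially integrable kernels. We also prove the conjecture of Cuny, Dedecker, Korepanov and Merlevède that the almost sure invariance principle holds with rate $O(\log n)$ for Young towers with exponential tails.

## 1. Introduction

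How close is a random process to its Brownian limit in the uniform norm? Besançon, Coutin, Decreusefond and Moyal [BCDM] asked this for processes driven by Poisson measures. For linear Hawkes processes on $[0,T]$ they obtained the Wasserstein rate $T^{-1/6}\log T$. Massat [M] obtained $T^{-1/10}\log T$ for compensated nonlinear Hawkes processes.

For i.i.d. summands with an exponential moment, Komlós, Major and Tusnády [KMT] found the optimal error: it is $O(\log n)$ before rescaling. Zaitsev [Z] proved the multidimensional version. The logarithmic rate is also known for processes that reduce to independent ones:

- density-dependent Markov chains (Kurtz [Ku]);
- geometrically ergodic Markov chains (Merlevède and Rio [MR]);
- regenerative processes (Bashtova and Shashkin [BS]).

For general functions of i.i.d. sequences, Berkes, Liu and Wu [BLW] obtained $o(n^{1/p})$, and Karmakar and Wu [KW] extended this to vectors. Under geometric dependence, the best rates known to us are scalar. They are $O((\log n)^2)$ for bounded variables and $O((\log n)^3)$ for exponential tails, due to Cuny, Dedecker and Merlevède [CDM].

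Cuny, Dedecker, Korepanov and Merlevède proved $O((\log n)^2)$ for nonuniformly expanding maps with exponential tails. They conjectured $O(\log n)$, both for that class and for the special case of the doubling map [CDKM2, Theorem 1.6 and Remark 1.7].

### Results

Let $(\varepsilon_i)_{i\in\mathbb Z}$ be i.i.d. random elements, called innovations. Let $X_k=f((\varepsilon_{k+i})_{i\in\mathbb Z})\in\mathbb R^d$ be integrable and centered, and put $S_n=X_1+\dots+X_n$. Write $\mathbb E_J$ for conditional expectation given $\varepsilon_J=(\varepsilon_i)_{i\in J}$. Our only dependence assumption is

$$\mathbb E\,|X_0-\mathbb E_{[-m,m]}X_0|\le Ce^{-cm}\qquad(m\ge0).\tag{A}$$

Throughout, $W$ is a Brownian motion in $\mathbb R^d$ with covariance matrix $\Sigma$, possibly degenerate.

**Theorem 1.** *Under* (A), *the following are equivalent.*

(i) *There are $a,C>0$ such that $\mathbb Ee^{a|S_m|}\le e^{Cm}$ for all $m\ge1$.*

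(ii) *There are $\Sigma$ and $\lambda,C>0$ such that, for every $n$, some coupling satisfies*
$$\mathbb E\exp\Big(\lambda\max_{k\le n}|S_k-W_k|\Big)\le C\sqrt n .$$

(iii) *There are $\Sigma$ and a coupling such that $|S_n-W_n|=O(\log n)$ almost surely.*

*In this case one can take $\Sigma=\lim n^{-1}\operatorname{Cov}S_n$.*

Condition (i) is automatic for bounded $X_0$. Statement (ii) gives the full KMT inequality
$$\mathbb P\Big(\max_{k\le n}|S_k-W_k|>C\log n+x\Big)\le Ce^{-\lambda x}.$$

Next, let $\mathsf N=(\mathsf N^1,\dots,\mathsf N^d)$ be the Hawkes process with empty history at time $0$ and intensities
$$\lambda^i_t=\phi_i\Big(\sum_j\int_{(0,t)}h_{ij}(t-s)\,\mathsf N^j(ds)\Big).$$
Here $\phi_i\ge0$ is $\alpha_i$-Lipschitz, and the kernels $h_{ij}$ may change sign. Let $\mathcal W_r$ denote the Wasserstein distance of order $r$ for the uniform norm on $[0,1]$.

**Theorem 2.** *Suppose that the matrix $(\alpha_i\|h_{ij}\|_1)$ has spectral radius less than $1$, that $\int_0^\infty e^{\beta t}|h_{ij}(t)|\,dt<\infty$ for some $\beta>0$ and all $i,j$, and that some $\phi_i(0)$ is positive. Put $\rho=\lim_{t\to\infty}\mathbb E\lambda_t$. There is $\Sigma\ne0$ such that, for all large $T$ and all $r\ge1$,*
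$$c\,\frac{\log T}{\sqrt T}\le\mathcal W_r\Big(\Big(\frac{\mathsf N_{Tt}-Tt\rho}{\sqrt T}\Big)_{t\le1},\,W\Big)\le C\,\frac{r+\log T}{\sqrt T}.$$
*The upper bound also holds for the compensated process $\mathsf N_t-\int_0^t\lambda_s\,ds$, with $\Sigma=\operatorname{diag}\rho$.*

The exponential moment of the kernel is a stronger assumption than those of [BCDM] and [M]. It covers exponential, Erlang and compactly supported kernels.

**Theorem 3.** *Let $\mathcal T$ be a nonuniformly expanding map in the sense of* [CDKM2, §2.1], *whose return time has an exponential tail. Let $\mu$ be its physical measure, and let $\varphi$ be a centered Hölder observable with values in $\mathbb R^d$. Then, under $\mu$, the sums $S_n=\sum_{k<n}\varphi\circ\mathcal T^k$ satisfy* (ii) *and* (iii). *If $\Sigma\neq0$, the rate cannot be improved to $o(\log n)$.*

For $d=1$ this is the conjecture of [CDKM2].

**Theorem 4.** *Let $\varepsilon_n$ be i.i.d. invertible real matrices with a strongly irreducible and proximal law. Suppose that $\mathbb E\max(\|\varepsilon_1\|,\|\varepsilon_1^{-1}\|)^a<\infty$ for some $a>0$, and let $\chi$ be the top Lyapunov exponent. Then there is a coupling with*
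$$\log\|\varepsilon_n\cdots\varepsilon_1\|=n\chi+W_n+O(\log n)\quad\text{a.s.}$$

The rate in [CDM] is $O((\log n)^3)$, or $O((\log n)^2)$ for compactly supported laws.

### Method

Dependence becomes negligible beyond a distance $L\asymp\log n$. Applying the usual KMT theorem to blocks of length $L$ costs at least $\sqrt L\log n$, because it ignores that block sums are already nearly Gaussian.

Section 2 quantifies this near-Gaussianity by a form of the Brydges–Spencer lace expansion [BrS]. A theorem of Götze and Zaitsev [GZ] can exploit it, but only for independent summands that have a Gaussian convolution factor.

Section 3 removes the need for that factor. We borrow Gaussian noise from some summands, use it to make other summands Gaussian, and then return it.

Section 4 creates independence by conditioning on separating blocks, as in [BLW]. Our blocks end at stopping times, chosen so that the influence of the boundary is bounded.

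Section 5 turns the resulting family of couplings into a single coupling with an exponential moment. Section 6 treats the applications.

**Conventions.** The positive constants $a,c,C,\delta$ may change from line to line. They never depend on $n$, $N$, $L$ or the intervals considered. In Sections 2 and 3 they depend only on the dimension and on the constants in the hypotheses. Intervals are integer intervals, except in continuous time.

## 2. Analyticity of block sums

In this section the innovations are independent, but need not be identically distributed.

A random vector $Y$ has *exponential tails* if $\mathbb Ee^{a|Y|}\le C$. It is *localized at $i$* if $\mathbb E|Y-\mathbb E_{[i-k,i+k]}Y|\le Ce^{-ck}$ for all $k\ge0$. We use two elementary facts.

**(F1)** If $Y'$ depends only on $\varepsilon_J$, then $\mathbb E|Y-\mathbb E_JY|\le2\mathbb E|Y-Y'|$. If $\tilde Y$ is obtained from $Y$ by resampling the innovations outside $J$, then
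$$\mathbb E|Y-\mathbb E_JY|\le\mathbb E|Y-\tilde Y|\le2\mathbb E|Y-\mathbb E_JY|.$$
Hence Lipschitz maps preserve localization. So do the operators $\mathbb E_J$, since they commute.

**(F2)** Suppose that for every integer $r\ge1$ we can write $Y=Y_r'+Y_r''$ with $\mathbb Ee^{a|Y_r'|}\le e^{Cr}$ and $\mathbb E|Y_r''|\le Ce^{-cr}$. Then $Y$ has exponential tails. Indeed, $\mathbb P(|Y|>x+1)\le e^{Cr-ax}+Ce^{-cr}$, and we take $r=\lceil\delta x\rceil$.

Call $Y$ *$m$-analytic* if, for complex $|z|<\delta$, the transform $\mathbb Ee^{z\cdot Y}$ is finite and nonzero and
$$|\log\mathbb Ee^{z\cdot Y}|\le Cm.$$
By Cauchy's estimates, after decreasing $\delta$, the first three derivatives of this logarithm are also $O(m)$. In particular,
$$\log\mathbb Ee^{s\cdot(Y-\mathbb EY)}\le Cm|s|^2\qquad\text{for real }|s|<\delta.\tag{1}$$

Consider random vectors $\Phi_J$ indexed by nonempty finite intervals, with $\Phi_J$ depending only on $\varepsilon_J$. Put $F_I=\sum_{J\subset I}\Phi_J$. Conversely, any family $(F_I)$ with $F_I$ depending only on $\varepsilon_I$ and $F_\emptyset=0$ arises in this way, from $\Phi_{\{u\}}=F_{\{u\}}$ and
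$$\Phi_{[u,v]}=F_{[u,v]}-F_{(u,v]}-F_{[u,v)}+F_{(u,v)}\qquad(u<v).$$
Call the family *regular* if, for all $J$,
$$\mathbb Ee^{a|F_J|}\le e^{C|J|},\qquad\mathbb E|\Phi_J|\le Ce^{-c|J|}.\tag{2}$$
The sum of two regular families is regular.

**Lemma 5.** *If $(F_J)$ is regular on $[1,m]$, then $F_{[1,m]}$ is $m$-analytic.*

*Proof.* Let $|z|$ be small. Put $\mathcal Z_k=\mathbb Ee^{z\cdot F_{[1,k]}}$ and $\mathcal Z_0=1$. Write
$$e^{z\cdot F_{[1,k]}}=\prod_ie^{z\cdot\Phi_{\{i\}}}\prod_{u<v}\big(1+(e^{z\cdot\Phi_{[u,v]}}-1)\big),$$
and expand the second product as a sum over graphs on $[1,k]$.

Call a graph on $[s,t]$ *connected* if every $i\in[s,t)$ satisfies $u\le i<v$ for some edge $uv$. Each graph on $[1,k]$ splits uniquely into an arbitrary graph on some $[1,s-1]$ and a connected graph on $[s,k]$. By independence,
$$\mathcal Z_k=\sum_{s=1}^k\mathcal Z_{s-1}w_{s,k},\tag{3}$$
where $w_{s,t}$ is the expected total weight of the connected graphs on $[s,t]$, including the vertex factors. Clearly $|w_{s,s}-1|\le C|z|$. We claim that
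$$|w_{s,t}|\le C|z|e^{-c(t-s)}\qquad(s<t).\tag{4}$$

For a connected graph on $[s,t]$, put $v_{-1}=s-1$, $v_0=s$ and
$$v_l=\max\{v:\ uv\text{ is an edge with }u\le v_{l-1}\},$$
stopping when $v_r=t$. This sequence is strictly increasing. A graph produces a prescribed sequence exactly when, for each $1\le l\le r$:

- every edge $uv$ with $v\in(v_{l-1},v_l]$ has $u>v_{l-2}$;
- at least one edge $uv_l$ has $u\le v_{l-1}$.

The total weight of these graphs is therefore $\prod_{l=0}^rh_l$, where $h_0=e^{z\cdot\Phi_{\{s\}}}$ and, for $l\ge1$,
$$h_l=e^{z\cdot(F_{(v_{l-2},v_l]}-F_{(v_{l-2},v_{l-1}]})}\big(1-e^{-z\cdot\Psi_l}\big),\qquad\Psi_l=\sum_{v_{l-2}<u\le v_{l-1}}\Phi_{[u,v_l]}.$$

Put $k_l=v_l-v_{l-1}$ and $n_l=k_l+k_{l-1}$. The vector $\Psi_l$ is a signed sum of four $F_I$ with $|I|\le n_l$, so $\|\Psi_l\|_8\le Cn_l$. Also $\|\Psi_l\|_1\le Ce^{-ck_l}$. Interpolation gives $\|\Psi_l\|_4\le Cn_le^{-ck_l}$. Using $|1-e^{-x}|\le|x|e^{|x|}$, Hölder's inequality and (2), we get
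$$\|h_l\|_2\le C|z|\,n_l\,e^{C|z|n_l-ck_l}\qquad(l\ge1).$$

The $h_l$ with $l$ even are independent, and so are those with $l$ odd. Hence $|\mathbb E\prod h_l|\le\prod\|h_l\|_2$. Moreover $\prod_{l\ge1}n_l\le\prod_{l\ge1}2k_l^2$ and $\sum_{l\ge1}n_l\le2(t-s)$. For small $|z|$ this gives
$$\Big|\mathbb E\prod_lh_l\Big|\le(C|z|)^re^{-c(t-s)}.$$
There are $\binom{t-s-1}{r-1}$ sequences of length $r$. Summing over $r$ gives $C|z|(1+C|z|)^{t-s-1}e^{-c(t-s)}$, which proves (4).

Fix $\theta\in(0,\frac12)$ with $e^{-c}<1-\theta$, where $c$ is the constant in (4). Suppose that $|\mathcal Z_j/\mathcal Z_{j-1}-1|\le\theta$ for $1\le j<k$. Then (3) and (4) give
$$|\mathcal Z_k/\mathcal Z_{k-1}-1|\le C|z|\sum_{j\ge0}e^{-cj}(1-\theta)^{-j}\le\theta$$
for $|z|<\delta$. By induction this holds for all $k$. Summing the principal logarithms of these ratios proves the lemma. ∎

For $u<v$ put $\Pi_{uv}=\mathbb E_{[u,v]}-\mathbb E_{(u,v]}-\mathbb E_{[u,v)}+\mathbb E_{(u,v)}$. This operator annihilates variables that do not depend on $\varepsilon_u$, and those that do not depend on $\varepsilon_v$. So, if $Y$ is localized at $i$,
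$$\mathbb E|\Pi_{uv}Y|\le Ce^{-c\max(|i-u|,|i-v|)}.\tag{5}$$

**Lemma 6.** *Let $(F_J)$ be regular on $[1,m]$, possibly zero. For $1\le i\le m$, let $Y_i$ be a function of all the innovations that is localized at $i$. Suppose that $\mathbb E\exp(a|\sum_{i\in J}Y_i|)\le e^{C|J|}$ for all intervals $J\subset[1,m]$. Then $F_{[1,m]}+\sum_iY_i$ is $m$-analytic.*

*Proof.* Merge the innovations of index at most $1$ into site $1$, and those of index at least $m$ into site $m$. By (F1), localization is preserved.

Put $F'_J=\mathbb E_J\sum_{i\in J}Y_i$, so that $F'_{[1,m]}=\sum_iY_i$. Jensen's inequality gives the first bound in (2). For $u<v$,
$$\Phi'_{[u,v]}=(\mathbb E_{[u,v]}-\mathbb E_{[u,v)})Y_u+(\mathbb E_{[u,v]}-\mathbb E_{(u,v]})Y_v+\sum_{u<i<v}\Pi_{uv}Y_i.$$
By localization and (5), each term has $L^1$ norm at most $Ce^{-c(v-u)}$. So $F+F'$ is regular, and Lemma 5 applies. ∎

## 3. Independent summands that are nearly Gaussian

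We use two published theorems. In both, $\zeta_1,\dots,\zeta_N$ are independent centered vectors in $\mathbb R^d$. They are coupled with independent centered Gaussian vectors $g_j$ having the same covariances, and $\Delta=\max_k|\sum_{j\le k}(\zeta_j-g_j)|$.

**Theorem Z** (a special case of [Z, Theorem 3]; see also §3 there). *If $|\zeta_j|\le K$ and $\operatorname{Cov}\zeta_j\ge\kappa\,\mathrm{Id}$ with $\kappa>0$, then some coupling satisfies $\mathbb Ee^{c\Delta}\le(2N)^C$. The constants depend only on $d,K,\kappa$.*

**Theorem GZ** ([GZ, Theorem 1.1]). *Let $0<\tau\le c$. Suppose that each $\zeta_j$ has the following properties:*

- *its covariance is $\mathrm{Id}$;*
- *its log-Laplace transform $\varphi$ is analytic for $|z|<1/\tau$, and satisfies $|\partial_u\partial_v^2\varphi(z)|\le\tau|u||v|^2$ there for all $u,v\in\mathbb R^d$;*
- *its law has $\mathcal N(0,b^2\mathrm{Id})$ as a convolution factor, where $b^2\ge2^{10}d^3\tau^2\max(1,\log(1/\tau))$.*

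*Then some coupling satisfies $\mathbb Ee^{c\Delta/\tau}\le(2N)^C$. The constants depend only on $d$.*

Let $L$ be a large integer, and let $N\le e^L$ be a multiple of $L$. For random sequences $x,y$ of length $N$, write $x\approx y$ if they can be coupled so that
$$\mathbb P\Big(\max_k\Big|\sum_{j\le k}(x_j-y_j)\Big|>CL\Big)\le CNe^{-cL}.$$
This is a symmetric relation between laws. By gluing couplings, it can be chained a bounded number of times. It is preserved when the same independent sequence is added to both sides.

By Strassen's theorem, $x\approx y$ is equivalent to
$$\mathbb P(x\in\mathcal K)\le\mathbb P(y\in\mathcal K^{CL})+CNe^{-cL}\qquad\text{for all closed }\mathcal K,$$
where $\mathcal K^r$ is the closed $r$-neighbourhood in the maximal partial sum norm. So it suffices to check $x\approx y$ for conditional laws, with uniform constants, outside an event of probability $CNe^{-cL}$.

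**Proposition 7.** *Let $\xi_1,\dots,\xi_N$ be independent, centered and $L$-analytic, with covariances $\Gamma_j$. Suppose that, for some $\Lambda\le CL$,*
$$cL\,\mathrm{Id}\le\Gamma_j\le\Lambda\,\mathrm{Id},\qquad\sum_{j\in J}\|\Lambda\,\mathrm{Id}-\Gamma_j\|\le CL\ \text{ for all intervals with }|J|\le L.\tag{6}$$
*Then $\xi\approx G$, where the $G_j\sim\mathcal N(0,\Gamma_j)$ are independent.*

*Proof.* In this proof, sequences that are added together are independent. For a set $\mathcal S$ of indices, $x^{\mathcal S}$ denotes $x$ with its terms outside $\mathcal S$ replaced by zero. Let the $\nu_j$ be independent, with
$$\nu_j\sim\mathcal N(0,\sigma^2\mathrm{Id}-\Gamma_j),\qquad\sigma^2=\Lambda+L^{1/4}.$$

*Step 1: borrowing noise.* The vector $(\xi_j+\nu_j)/\sigma$ has covariance $\mathrm{Id}$. Its log-Laplace transform is analytic for $|z|<\delta\sigma$, with third derivatives $O(L/\sigma^3)$. So Theorem GZ applies with $\tau=CL^{-1/2}$ and $b^2=L^{1/4}/\sigma^2$. Since $\sigma\tau\le C$ and $N\le e^L$, it yields
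$$\xi^{\mathcal S}+\nu^{\mathcal S}\approx G^{\mathcal S}+\nu^{\mathcal S}\qquad\text{for every }\mathcal S.$$

Say that $y$ *contains* $x$ if $y\approx y'+x$ for some $y'$ independent of $x$. If $y$ contains $\nu^{\mathcal S}$, then
$$y+\xi^{\mathcal S}\approx y'+\nu^{\mathcal S}+\xi^{\mathcal S}\approx y'+\nu^{\mathcal S}+G^{\mathcal S}\approx y+G^{\mathcal S}.\tag{7}$$
Note that $y$ is restored at the end of this chain.

*Step 2: moving noise.* Let $g$ and $x$ be centered Gaussian sequences with independent terms. Suppose that $[1,N]$ is partitioned into intervals $J$ on which
$$\sum_{j\in J}\operatorname{Cov}x_j\le\sum_{j\in J}\operatorname{Cov}g_j\le CL\,\mathrm{Id}.$$
Then $g$ contains $x$.

To see this, let $g'$ have one Gaussian term in each $J$, with covariance equal to the difference of the two sums. Couple $g$ and $g'+x$ so that their sums over each $J$ agree. Each partial sum inside an interval exceeds $L$ in norm with probability at most $Ce^{-cL}$. A union bound gives $g\approx g'+x$.

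*Step 3: a sparse set becomes Gaussian.* Cut $[1,N]$ into *long intervals* of length $L$. Cut each of these into *stretches* of length between $M=\lfloor L^{2/3}\rfloor$ and $2M$. In each stretch choose an even index minimizing $\|\Lambda\,\mathrm{Id}-\Gamma_j\|$, and let $\mathcal S$ be the set of chosen indices.

By (6), $\|\operatorname{Cov}\nu_j\|\le CL^{1/3}$ for $j\in\mathcal S$. So the total covariance of $\nu^{\mathcal S}$ on a long interval is at most $CL^{2/3}\mathrm{Id}$. We show that the odd-indexed part of $\xi$ contains $\nu^{\mathcal S}$.

Analyticity and (6) give $|\mathbb Ee^{\mathrm it\cdot\xi_j}|\le e^{-cL|t|^2}$ for $|t|<\delta$. By Esseen's concentration inequality, every unit cube has probability at most
$$C\int_{|t|<\delta}|\mathbb Ee^{\mathrm it\cdot\xi_j}|\,dt\le C_1L^{-d/2}$$
under the law of $\xi_j$.

Tile $\mathbb R^d$ by cubes of integer side $\ell\le\sqrt L$. By Chebyshev's inequality, some $C_2L^{d/2}\ell^{-d}$ tiles or fewer carry probability at least $3/4$. Call a tile *heavy* for $j$ if its probability is at least $\ell^dL^{-d/2}/(4C_2)$. Then $\xi_j$ falls in a heavy tile with probability at least $1/2$.

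A slab of width $1$ meets at most $C_3\ell^{d-1}$ of the unit cubes of a tile. Conditionally on a heavy tile, the slab therefore has probability at most $4C_1C_2C_3/\ell$. Fix the constant $\ell$ so that this is at most $1/2$. Then the conditional covariance of $\xi_j$ in any heavy tile is at least $\mathrm{Id}/8$.

Now condition on the tiles containing the odd-indexed $\xi_j$, and on the values of those that are not in heavy tiles. The odd-indexed part of $\xi$ becomes a deterministic sequence plus independent, bounded, centered vectors at the heavy indices. Theorem Z replaces these vectors, in the sense of $\approx$, by a Gaussian sequence $g$.

By Hoeffding's inequality, outside an event of probability $Ne^{-cL}$, every long interval has at least $L/8$ heavy indices. The total covariance of $g$ on each long interval then lies between $(L/64)\mathrm{Id}$ and $CL\,\mathrm{Id}$. By Step 2, $g$ contains $\nu^{\mathcal S}$.

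The law of $\nu^{\mathcal S}$ does not depend on the conditioning. Hence the odd-indexed part of $\xi$, and therefore $\xi^{\mathcal S^c}$, contains $\nu^{\mathcal S}$ unconditionally. By (7),
$$\xi\approx\xi^{\mathcal S^c}+G^{\mathcal S}.$$

*Step 4: the remaining terms become Gaussian.* Group consecutive stretches into intervals of between $r$ and $2r$ stretches, where $r$ is a constant. For large $L$ these intervals have length at most $L$.

On each of them, the total covariance of $\nu^{\mathcal S^c}$ is at most $(CL+4rL^{11/12})\mathrm{Id}$, with $C$ independent of $r$. The total covariance of $G^{\mathcal S}$ lies between $rcL\,\mathrm{Id}$ and $2r\Lambda\,\mathrm{Id}$. For $r$ large enough, Step 2 shows that $G^{\mathcal S}$ contains $\nu^{\mathcal S^c}$. By (7), $G^{\mathcal S}+\xi^{\mathcal S^c}\approx G$. ∎

## 4. Dependent summands

**Proposition 8.** *Assume* (A) *and* (i). *Then $\Sigma=\lim n^{-1}\operatorname{Cov}S_n$ exists. For all integers $n,L\ge1$ there is a coupling with*
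$$\mathbb P\Big(\max_{k\le n}|S_k-W_k|>CL\Big)\le Cne^{-cL}.$$

The proof occupies this section. We may assume that $L$ is large and $n\le e^{L/2}$, since otherwise the bound is trivial for suitable constants. Put $N=nL$.

### 4.1 Decomposition over intervals

Put $F_J=\sum_{k\in\mathbb Z}\mathbb E_JX_k$. Then
$$F_J-\sum_{k\in J}X_k=\sum_{k\notin J}\mathbb E_JX_k+\sum_{k\in J}(\mathbb E_JX_k-X_k).$$
By (A), the terms at distance more than $r$ from both endpoints of $J$ have total $L^1$ norm at most $Ce^{-cr}$. By (i) and Jensen's inequality, the sum of the other terms has an exponential moment at most $e^{Cr}$. So (F2) shows that
$$F_J-\sum_{k\in J}X_k\quad\text{has exponential tails, uniformly in }J.\tag{8}$$

For $u<v$ we have $\Phi_{[u,v]}=\sum_k\Pi_{uv}X_k$. By (5), (8) and (i), the family $(F_J)$ is regular. Interpolation gives $\|\Phi_J\|_4\le Ce^{-c|J|}$. By construction,
$$\Phi_J\text{ has mean zero when either endpoint innovation of }J\text{ is integrated out.}\tag{9}$$

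Of two distinct intervals, one has an endpoint outside the other. So the $\Phi_J$ are orthogonal, and
$$\operatorname{Cov}F_J=|J|\Sigma+O(1),\qquad\Sigma:=\sum_{k\ge1}\operatorname{Cov}\Phi_{[1,k]}.$$
By (8), $n^{-1}\operatorname{Cov}S_n\to\Sigma$, and it suffices to approximate the process $(F_{(0,k]})_k$.

Every $\Phi_J$ takes its values in the range of $\Sigma$. If $\Sigma=0$ we are done. Otherwise we restrict to this range and change coordinates so that $\Sigma=\mathrm{Id}$.

Let $B_j=((j-1)L,jL]$. Replace $\Phi_J$ by zero unless $J$ lies in the union of two adjacent blocks. The discarded terms have $|J|>L$, so those with $J\subset(0,n]$ have total $L^1$ norm at most $Cne^{-cL}$. The truncated version of $F_I$ is
$$\sum_j\big(F_{I\cap(B_j\cup B_{j+1})}-F_{I\cap B_j}\big).$$
This splits into three sums of independent terms. By Hölder's inequality, the truncated family is regular, uniformly in $L$.

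**For the rest of Section 4, $F$ and $\Phi$ denote the truncated family**, and sums run over the retained intervals. Property (9) still holds. We also have $\operatorname{Cov}F_J=|J|\,\mathrm{Id}+O(1)$ for $|J|\le5L$.

Define
$$V_j=\sum_{\max J\in(5jL,\,5(j+1)L]}\Phi_J,\qquad0\le j<N.$$
These vectors are centered and orthogonal, with covariance $5L\,\mathrm{Id}+O(e^{-cL})$.

For $5jL\le k\le5(j+1)L$, the difference $F_{(0,k]}-\sum_{l<j}V_l$ is a signed sum of at most five $F_J$ with $|J|\le6L$. It exceeds $CL$ with probability at most $Ce^{-L}$. The same is true of $W_k-W_{5jL}$. It therefore remains to prove
$$V\approx\sqrt{5L}\,Z,\tag{10}$$
where $Z$ is a sequence of independent standard Gaussian vectors.

### 4.2 Good cuts

Let $0\le i<L$. Say that $J$ *crosses* $i$ if it contains both $i$ and $i+1$. Every retained interval that crosses $i$ lies in $(-L,2L]$. For a small constant $\gamma>0$, define
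$$\Theta_i=\sum_{J\text{ crosses }i}e^{\gamma|J|}|\Phi_J|,\qquad\Xi_i=\max_I\Big|\sum_{J\subset I,\ J\text{ crosses }i}\Phi_J\Big|,$$
$$A_i=\sum_{(J,J')}\mathbb E_{(-\infty,i]}\big[\Phi_J\Phi_{J'}^{\mathsf T}\big],\qquad R_i=\mathbb E_{(-\infty,i]}\big[\Theta_i+e^{\gamma\Xi_i}\big]+\|A_i\|.$$
The sum defining the symmetric matrix $A_i$ runs over pairs of intervals with the same right endpoint, at least one of which crosses $i$. Both $A_i$ and $R_i$ depend only on $\varepsilon_{(-L,i]}$.

We claim that
$$A_i\text{ and }R_i\text{ are localized at }i,\qquad\mathbb E\|A_i\|^2+\mathbb ER_i\le C.\tag{11}$$
The required bounds for $\Theta_i$ and $A_i$ follow by summing $\|\Phi_J\|_4\le Ce^{-c|J|}$.

For $\Xi_i$, let $\Xi_{i,r}$ be the maximum restricted to $I\subset[i-r,i+r]$. It is a maximum of $O(r^2)$ terms, each the norm of a signed sum of three $F$'s. So it has an exponential moment at most $e^{Cr}$. Moreover,
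$$0\le\Xi_i-\Xi_{i,r}\le\sum_{J\text{ crosses }i,\ J\not\subset[i-r,i+r]}|\Phi_J|,$$
and the right side has mean at most $Ce^{-cr}$. By (F2), $\Xi_i$ has exponential tails. Finally,
$$e^{\gamma\Xi_i}-e^{\gamma\Xi_{i,r}}\le e^{\gamma\Xi_i}\min\big(1,\gamma(\Xi_i-\Xi_{i,r})\big).$$
For small $\gamma$, Cauchy–Schwarz shows that $e^{\gamma\Xi_i}$ is localized at $i$. With (F1), this proves (11).

Adjoin to each $\varepsilon_i$ an independent uniform variable $U_i\in[0,1]$. Fix a constant $K\ge2\max_i\mathbb ER_i$, and call $i$ *good* if $R_i\le K+U_0$. Let $p$ be the first good index in $[0,L)$. If there is none, declare *failure* and put $p=L-1$.

The variables $\min(R_i/K,1)$ are bounded, localized, and have mean at most $1/2$. Lemma 6 and (1) therefore give
$$\mathbb P(\text{no good index in }[0,k))\le e^{-ck}\qquad(k\le L).\tag{12}$$

Define
$$b^+=F_{(-L,p]}-F_{(-L,0]},\qquad D^+=A_p\mathbf 1_{\{\text{no failure}\}}-\sum_{0<\min J\le p}\operatorname{Cov}\Phi_J.$$
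Then $\|D^+\|\le C+p$.

**Lemma 9.** *The vector $Y^+=(b^+,D^+)$ has exponential tails and is localized at $0$.*

*Proof.* We have $|b^+|\le\Xi_0+|F_{(0,p]}|$. By (2) and (12),
$$\mathbb P(|F_{(0,p]}|>x)\le e^{-ck}+\sum_{i\le k}e^{Ci-ax}.$$
Taking $k=\lfloor\delta x\rfloor$ gives exponential tails for $b^+$. Those of $D^+$ follow from (12).

The vector $Y^+$ depends only on $\varepsilon_{(-L,L)}$. So, to prove localization, it suffices to resample outside $[-2k,2k]$ for $1\le k<L$. Mark resampled quantities by a tilde.

For $0\le i<k$, each of $R_i$, $A_i$ and $F_{(-L,i]}-F_{(-L,0]}$ changes by at most $Ce^{-ck}$ in $L^1$. The variable $U_0$ is unchanged, and is independent of $(R_i,\tilde R_i)$. So the goodness of $i$ changes with probability at most $\mathbb E|R_i-\tilde R_i|$.

Together with (12), this shows that outside an event of probability $Ce^{-ck}$ there is no failure and $p=\tilde p<k$. On the exceptional event we use Cauchy–Schwarz and the tail bound. We obtain $\mathbb E|Y^+-\tilde Y^+|\le Ce^{-ck}$. ∎

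### 4.3 The hidden intervals become Gaussian

Perform the mirror image of this construction under $i\mapsto4L+1-i$, marking its quantities by a superscript minus. It scans leftwards and produces a cut $q\in(3L,4L]$, using only $\varepsilon_{(q,5L]}$. It also produces $Y^-=(b^-,D^-)$, where $b^-=F_{(q,5L]}-F_{B_5}$. This vector has exponential tails and is localized at $4L+1$.

Translate both constructions by $5jL$ to obtain $p_j$, $q_j$ and $Y_j^\pm=(b_j^\pm,D_j^\pm)$. For $0\le j<N$, call $H_j=(p_j,q_j]$ a *hidden interval*. It contains $B_{5j+2}\cup B_{5j+3}$.

Let $\mathcal G$ be generated by these cuts and by the innovations outside the hidden intervals. The event that the cuts take prescribed values depends only on the innovations outside the corresponding hidden intervals. Hence, given $\mathcal G$, the hidden innovations are independent and have their original law.

We have
$$V_j=b_j^++b_j^-+F_{B_{5j+5}}+\xi_j,\qquad\xi_j=\sum_{J\cap H_j\ne\emptyset}\Phi_J.$$
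The first three terms are $\mathcal G$-measurable, and the $\xi_j$ are conditionally independent. Each retained $J$ that meets $H_j$ has an endpoint in $H_j$. By (9), the $\xi_j$ are therefore conditionally centered.

*Conditional covariance.* Take $j=0$ and $H=H_0$. An interval meeting $H$ either lies in $H$, crosses $p$, or crosses $q$. Terms of the last two kinds are conditionally independent of each other, because they depend on $(-L,2L]$ and $(2L,5L]$ respectively.

By (9), two terms of the first two kinds are conditionally orthogonal unless they have the same right endpoint. The mirror statement holds at $q$. Thus
$$\Gamma_0:=\operatorname{Cov}(\xi_0\mid\mathcal G)=\sum_{J\subset H}\operatorname{Cov}\Phi_J+A_p+A_q^-.\tag{13}$$
Put $\Gamma=\operatorname{Cov}F_{(0,4L]}=4L\,\mathrm{Id}+O(1)$. In the absence of failure, (13) and its translates give
$$\Gamma_j=\Gamma+D_j^++D_j^-=|H_j|\,\mathrm{Id}+O(1).\tag{14}$$

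*Conditional analyticity.* For intervals $I\subset H$, put $\hat\Phi_I=\sum_{J\cap H=I}\Phi_J$. Given $\mathcal G$, this depends only on $\varepsilon_I$. The associated family has $\hat F_H=\xi_0$, and
$$|\hat F_I|\le|F_I|+\Xi_p+\Xi_q^-,\qquad|\hat\Phi_I|\le|\Phi_I|+e^{-\gamma|I|}(\Theta_p+\Theta_q^-).$$
In the absence of failure, $\mathbb E[\Theta_p+e^{\gamma\Xi_p}\mid\mathcal G]\le R_p\le K+1$, and likewise at $q$. So $\hat F$ is regular under the conditional law, with deterministic constants. By Lemma 5, each $\xi_j$ is conditionally $L$-analytic.

Each of the sequences $(p_j-5jL)_j$ and $((5j+4)L-q_j)_j$ is i.i.d. with exponential tails. So, outside an event of probability $CNe^{-cL}$, there is no failure and
$$\sum_{j\in J}(4L-|H_j|)\le CL\qquad\text{for all intervals with }|J|\le L.$$
By (14), condition (6) then holds with $\Lambda=4L+C$. We may therefore apply Proposition 7 conditionally on $\mathcal G$.

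The matrices $\Gamma/2+D_j^\pm$ are positive definite, since $\|D_j^\pm\|\le L+C$. Take new independent standard Gaussian vectors $Z_j^\pm$, and put
$$\beta_j^\pm=b_j^\pm+(\Gamma/2+D_j^\pm)^{1/2}Z_j^\pm,\qquad V_j'=\beta_j^++\beta_j^-+F_{B_{5j+5}}.$$
Proposition 7 and (14) give $V\approx V'$.

### 4.4 The remaining pieces are independent

Regroup the terms as
$$\eta_j=\beta_j^-+F_{B_{5j+5}}+\beta_{j+1}^+.$$
This vector depends only on $Z_j^-$, $Z_{j+1}^+$ and the innovations in $B_{5j+4}\cup B_{5j+5}\cup B_{5j+6}$. So the $\eta_j$ are i.i.d. Also
$$\sum_{l<j}(V_l'-\eta_l)=\beta_0^+-\beta_j^+,\tag{15}$$
and $\mathbb P(|\beta_j^+|>L)\le Ce^{-cL}$. Hence $V'\approx\eta$.

Given $\mathcal G$, both $V$ and $V'$ have independent terms, and their means agree. Their conditional covariances differ only on failure. By (11), (12) and (13), the expected difference is $O(e^{-cL})$ per term. So $\mathbb E\eta_0=0$, and
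$$\operatorname{Cov}\sum_{j<N}V_j'=N\big(5L\,\mathrm{Id}+O(e^{-cL})\big).$$
This computation is valid for every $N$. Letting $N\to\infty$ in it with $L$ fixed, and using (15), gives
$$\operatorname{Cov}\eta_0=5L\,\mathrm{Id}+O(e^{-cL}).\tag{16}$$

Integrating out the Gaussian vectors, we find
$$\mathbb Ee^{z\cdot\eta_0}=e^{z^{\mathsf T}\Gamma z/2}\,\mathbb E\exp\Big(z\cdot(F_{B_5}+b_0^-+b_1^+)+\tfrac12z^{\mathsf T}(D_0^-+D_1^+)z\Big).$$
Apply Lemma 6 in dimension $d+d^2$ to the family $(F_J,0)$ on $B_5$. Place $Y_0^-$ at the site $4L+1$, place $Y_1^+$ at the site $5L$, and place zero elsewhere. Lemma 9 verifies the hypotheses. Evaluating the resulting transform at $(z,zz^{\mathsf T}/2)$ shows that $\eta_0$ is $L$-analytic.

Proposition 7, with $\Lambda=5L+1$, now gives $\eta\approx(\operatorname{Cov}\eta_0)^{1/2}Z$. By (16) and Markov's inequality, $(\operatorname{Cov}\eta_0)^{1/2}Z\approx\sqrt{5L}\,Z$. This proves (10), and with it Proposition 8. ∎

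## 5. Proof of Theorem 1

**(i) implies (ii).** The coupling in Proposition 8 depends on $L$. We obtain a single coupling by duality.

Let $\mu_S$ and $\mu_W$ be the laws of $(S_k)_{k\le n}$ and $(W_k)_{k\le n}$, with the norm $\|x\|=\max_k|x_k|$. For $u\in(0,1)$ put $w=\min(u,1-u)$. We claim that there is $C_0$ such that, for closed sets $\mathcal K$,
$$\mu_S(\mathcal K)\ge u\ \Longrightarrow\ \mu_W(\mathcal K^{r(u)})\ge u,\qquad r(u)=C_0\log(2n/w).\tag{17}$$

Proposition 8, with $L=O(\log(2n/w))$, gives $\mu_W(\mathcal K^{CL})\ge u-w/(2\sqrt n)$. Let $Q$ be the standard normal quantile function. Since $Q'(t)\le C/\min(t,1-t)$,
$$Q(\mu_W(\mathcal K^{CL}))\ge Q(u)-C/\sqrt n.$$
The measure $\mu_W$ is a $C\sqrt n$-Lipschitz image of a standard Gaussian measure. By Gaussian isoperimetry, enlarging a set by $t$ increases $Q\circ\mu_W$ by at least $ct/\sqrt n$. A further enlargement by a constant therefore proves (17).

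Put $\lambda=1/(2C_0)$. Let $\varphi,\psi$ be bounded continuous functions with $\varphi(x)-\psi(y)\le e^{\lambda\|x-y\|}$. Define
$$\varphi^*(u)=\max\{t:\mu_S(\varphi\ge t)\ge u\},$$
and define $\psi^*$ in the same way from $\mu_W$. Applying (17) to $\mathcal K=\{\varphi\ge\varphi^*(u)\}$ gives $\psi^*(u)\ge\varphi^*(u)-e^{\lambda r(u)}$. Hence
$$\int\varphi\,d\mu_S-\int\psi\,d\mu_W=\int_0^1(\varphi^*-\psi^*)\,du\le\int_0^1\sqrt{2n/w}\,du=4\sqrt n.$$
Kantorovich duality [V, Theorem 5.10] for the cost $e^{\lambda\|x-y\|}$ now gives (ii).

**(ii) implies (i).** This follows from Cauchy–Schwarz and $\mathbb Ee^{\lambda|W_m|}\le e^{Cm}$.

**(i) implies (iii).** Put $n_k=2^{2^k}$, and use the untruncated family $F$ of §4.1. The paths $(F_{(n_k,m]})_{n_k<m\le n_{k+1}}$ are independent for different $k$.

By (ii) and (8), each path can be coupled with a Brownian segment so that the error is at most $C2^k$, except with probability $Ce^{-2^k}$. Realize these couplings with independent auxiliary randomness. The segments are then independent, so they can be concatenated into a Brownian motion.

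By (8) and the Borel–Cantelli lemma, the error for $S$ accumulated on the $k$th segment is almost surely $O(2^k)$. Summing over the segments up to time $n$ gives $O(\log n)$.

**(iii) implies (i).** By (iii) and a Gaussian union bound, there is $C_1$ such that, for all $n\ge3$,
$$\mathbb P\Big(\max_{m\le\log n,\ k+m\le n}|S_{k+m}-S_k|\le C_1\log n\Big)\ge\tfrac12.\tag{18}$$

Suppose that (i) fails. Then for every $K\ge1$ there are $m\ge1$ and $x\ge K^2m$ with $\mathbb P(|S_m|>x)>e^{-x/K}$. Otherwise, integrating the tail would give (i) with $a=1/(2K)$.

Take $K$ large, $n=\lceil e^{4x/K}\rceil$ and $r=\lceil\sqrt n\rceil$. Then $m\le\log n$ and $n\ge e^{4K}$. By (A), the vector $S'=\mathbb E_{[1-r,m+r]}S_m$ satisfies $\mathbb P(|S_m-S'|>1)\le Cme^{-cr}$.

The translates of $S'$ by $3rj$, for $0\le j\le\sqrt n/4$, are independent. Each exceeds $x-1$ in norm with probability at least $n^{-1/4}/2$. So, with probability tending to $1$ as $K\to\infty$, the maximum in (18) is at least $x-2\ge(K/5)\log n$. This contradicts (18). ∎

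## 6. Applications

### Proof of Theorem 2

Use the Poisson embedding of [BM], namely $\mathsf N^i(dt)=\pi^i(dt\times[0,\lambda_t^i])$, where the $\pi^i$ are independent unit-rate Poisson measures on $\mathbb R\times\mathbb R_+$. Let $\varepsilon_k$ be their restriction to the time interval $(k-1,k]$, translated to $(0,1]$.

Let $(\mathsf N^{(s)},\lambda^{(s)})$ be the solution with empty history at time $s$. Write $\kappa(t)=(\alpha_i|h_{ij}(t)|)_{ij}$ and $K_\beta=\int_0^\infty e^{\beta t}\kappa(t)\,dt$. Decrease $\beta$ so that $K_\beta$ has spectral radius less than $1$. Inequalities between vectors are coordinatewise.

*Exponential moments.* The process $\mathsf N^{(s)}$ is dominated by the linear Hawkes process with baseline $\phi(0)$ and kernel $\kappa$, driven by the same measures. In particular,
$$\mathbb E\lambda_t^{(s)}\le\bar\rho:=(\mathrm{Id}-K_0)^{-1}\phi(0).$$

The linear process is a Poisson cluster process [HO]. Let $M_i$ be the counting measure of the birth times in a cluster started at time $0$ by a point of type $i$. Its total mass $|M_i|$ is the total progeny of a subcritical multitype Poisson branching process, so it has an exponential moment. For a time interval $I$ and small $a$, the exponential formula for Poisson measures gives
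$$\log\mathbb Ee^{a|\mathsf N^{(s)}(I)|}\le\sum_i\phi_i(0)\int\mathbb E\big[e^{aM_i(I-t)}-1\big]dt\le|I|\sum_i\phi_i(0)\,a\,\mathbb E\big[|M_i|e^{a|M_i|}\big].$$

For any counting process with intensity $\lambda$, the exponential supermartingale gives $\mathbb E\exp\big(-a\mathsf N(I)+(1-e^{-a})\int_I\lambda\big)\le1$. By Cauchy–Schwarz, $\int_I\lambda^{(s)}$ therefore also has an exponential moment at most $e^{C|I|}$.

*Dependence.* For $s'<s<t$, put $u(t)=(\mathbb E|\lambda_t^{(s'),i}-\lambda_t^{(s),i}|)_i$. This function is bounded, and the Lipschitz property gives
$$u(t)\le\int_s^t\kappa(t-v)u(v)\,dv+\int_{t-s}^\infty\kappa(v)\,dv\;\bar\rho.$$
Let $U$ be the coordinatewise supremum of $e^{\beta(t-s)}u(t)$ over a bounded interval $(s,t_1]$. Then $U\le K_\beta U+K_\beta\bar\rho$. Therefore $u(t)\le Ce^{-\beta(t-s)}$.

It follows that the limit $\rho$ exists. It also follows that
$$Y_k^{(s)}=\Big(\mathsf N^{(s)}((k-1,k]),\ \int_{k-1}^k\lambda_t^{(s)}dt\Big)$$
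converges in $L^1$, as $s\to-\infty$, to a stationary function $Y_k$ of the innovations. Its mean is $(\rho,\rho)$, and $\mathbb E|Y_k-Y_k^{(s)}|\le Ce^{-\beta(k-s)}$ for $s\le k-1$. So $X_k=Y_k-(\rho,\rho)$ satisfies (A). By Fatou's lemma it satisfies (i).

*Upper bound.* By (F2), $\sum_{k\ge1}|Y_k-Y_k^{(0)}|$ has exponential tails. So do the oscillations of $\mathsf N$, $\int\lambda$ and $W$ over unit time intervals. Theorem 1(ii) and Hölder's inequality give a coupling in which
$$\Delta=\sup_{t\le T}|\mathsf N_t-t\rho-W_t|\quad\text{satisfies}\quad\mathbb Ee^{c\Delta}\le CT.$$
Thus $\|\Delta\|_r\le C(r+\log T)$, and Brownian scaling gives the upper bound.

Subtracting the two halves of $X_k$ gives the same bound for the compensated process. Its limiting covariance is $\operatorname{diag}\rho$, by the formula for its quadratic variation.

*Nondegeneracy.* The Lipschitz property gives $\rho\ge\phi(0)-K_0\rho$. So $\rho_i>0$ for some $i$. Suppose that $\Sigma_{ii}=\lim t^{-1}\operatorname{Var}\mathsf N_t^i$ vanishes.

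Repeat the construction with a time step $t_0$ such that $\rho_it_0\notin\mathbb Z$. By §4.1, the $i$th coordinate of every $F_J$ is zero. By (8), the sums $S_n^i$ are bounded in $L^2$. Taking a weak limit point of their Cesàro averages gives $X_1^i=g\circ\vartheta-g$ for some $g\in L^2$, where $\vartheta$ is the shift.

Since $X_1^i+\rho_it_0$ is an integer, $e^{2\pi\mathrm ig}$ is an eigenfunction of the shift with eigenvalue different from $1$. This is impossible, because an i.i.d. shift is mixing. Hence $\Sigma_{ii}>0$.

*Lower bound.* The process $\mathsf N^i$ is nondecreasing. So, in any coupling,
$$W_t^i-W_{t+s}^i\le\rho_is+2\Delta\qquad(0\le t\le T-s).$$
Take $s=\theta\log T$, and maximize over $\lfloor T/s\rfloor$ disjoint intervals. For large $T$ this gives
$$2\,\mathbb E\Delta\ge(c\sqrt\theta-\rho_i\theta)\log T,$$
with $c$ independent of $\theta$. Choosing $\theta$ small completes the proof. ∎

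### Proof of Theorem 3

We use the Markov coding of [Ko] and [CDKM1], as summarized in [CDKM2, §2]. It does not depend on the observable. It represents $(\varphi\circ\mathcal T^k)_k$ in law as
$$X_k=\psi(g_k,g_{k+1},\dots).$$
Here $\psi$ is bounded and Hölder, and $g_{k+1}=U(g_k,\varepsilon_{k+1})$ is a stationary renewal chain driven by i.i.d. innovations.

As in [CDKM1, Appendix A], we may assume that the chain is aperiodic. Indeed, if its period is $e$, we discard fewer than $e$ initial terms and group the rest in blocks of $e$. This changes the sums by $O(1)$.

Lemma 2.1 and Proposition 2.3 of [CDKM2] state the following.

- Two copies of the chain, with independent stationary initial states and common innovations, fail to meet within $m$ steps with probability at most $Ce^{-cm}$.
- The oscillation of $\psi$ over all continuations of $(g_0,\dots,g_m)$ has expectation at most $Ce^{-cm}$.

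Extend $(g_k,\varepsilon_k)$ to a two-sided stationary sequence. Define $X_0'$ by restarting the chain at time $-m$ from an independent stationary state, keeping $\varepsilon_{(-m,m]}$, and resampling all later innovations. Given $\varepsilon_{(-m,m]}$, the vectors $X_0$ and $X_0'$ are i.i.d. The two estimates therefore give
$$\mathbb E|X_0-\mathbb E_{(-m,m]}X_0|\le\mathbb E|X_0-X_0'|\le Ce^{-cm}.$$
So $X_0$ is a function of the innovations and satisfies (A). It is bounded, so Theorem 1 applies.

For optimality, the increments of $S$ over $\theta\log n$ steps are at most $\|\varphi\|_\infty\theta\log n$. If $\Sigma\ne0$, then with probability tending to $1$, some increment of $W$ of that length in $[0,n]$ exceeds $c\sqrt\theta\log n$. Taking $\theta$ small rules out an error $o(\log n)$. ∎

### Proof of Theorem 4

For a unit vector $x$, put
$$X_{k,x}=\log\|\varepsilon_k\cdots\varepsilon_1x\|-\log\|\varepsilon_{k-1}\cdots\varepsilon_1x\|-\chi.$$
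Let $(X_k)$ be the stationary sequence obtained by drawing $x$ independently from the stationary measure on projective space. It is proved in [CDM, §3.1] that
$$\sup_{x,y}\mathbb E|X_{k,x}-X_{k,y}|\le Ce^{-ck}.$$
As in the preceding proof, this gives (A). Condition (i) holds because $|X_k|$ is bounded by $|\chi|+\log\max(\|\varepsilon_k\|,\|\varepsilon_k^{-1}\|)$, and these bounds are i.i.d. with an exponential moment. So (iii) holds for $(X_k)$.

The displayed estimate also shows that $\sum_k|X_{k,x}-X_k|<\infty$ almost surely, for each fixed $x$. Apply this to the vectors of an orthonormal basis. The norm of a matrix is comparable to the largest norm of its columns, so the theorem follows. ∎
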